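\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,total={164mm,237mm},left=23mm,top=30mm]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Order of the Phase Transition in Random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of the satisfiability transition of random $k$-SAT for every fixed $k\ge3$.
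When clauses are added one at a time, the last satisfiable formula has a backbone of linear size in
probability, whereas $j$ clauses earlier the expected size of the backbone is $O(ne^{-cj}+1/n)$.
This proves the hitting-time form of the discontinuity predicted by Monasson, Zecchina,
Kirkpatrick, Selman, and Troyansky. We also show that the fixed-density form of the prediction is
false. At distance $\eps$ above the threshold, the backbone of the optimal assignments has a mean
density that tends to zero with $\eps$, and the expected minimum number of violated clauses is
$\eps n/(\log(1/\eps))^{1+o(1)}$. For random $(2+p)$-SAT, the jump occurs whenever the threshold
lies below that of the $2$-clauses alone. The proofs turn Carenini's local-to-random replacement
principle into a contracting recursion, which shows that a random unit clause is worth only a
bounded number of random $k$-clauses.
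\end{abstract}

\maketitle

\section{Introduction}

A phase transition in a random discrete structure can happen in two ways. The giant component of a
random graph grows continuously: shortly after its birth it holds only a small fraction of the
vertices. The $3$-core is born with a positive fraction of them~\cite{PSW}. Transitions of the first
kind are said to be of second order, and those of the second kind of first order. The order is a
separate question from the location and the width of a transition. It asks what the structure looks
like at the moment when the transition takes place.

For random $k$-SAT, much is now known about location and width. Friedgut~\cite{Friedgut} proved that
the threshold is sharp, and Ding, Sly, and Sun~\cite{DSS} located it for large $k$. Carenini bounded
the scaling window by $O(n/\log n)$ clauses~\cite{Carenini1}, and then by $O(n^{1/2+1/k})$, proving
that the critical density converges to a constant $\alpha_k$ for every $k\ge3$~\cite{Carenini2}. A
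second proof of convergence is due to OpenAI~\cite{OpenAI1}, and Panchenko~\cite{Panchenko} has
related $\alpha_k$ to the zero-temperature M\'ezard--Parisi formula.

The question of order was raised by Monasson, Zecchina, Kirkpatrick, Selman, and
Troyansky~\cite{MZKST,MZKST2}. Their order parameter is the \emph{backbone}: the set of variables
that take the same value in all assignments violating the fewest clauses. From replica calculations
and experiments, they predicted that the density of the backbone leaves zero continuously for $k=2$
and jumps at the threshold for $k\ge3$. For the mixture of $2$-clauses and $3$-clauses known as
$(2+p)$-SAT, they predicted that the order changes at the value of $p$ where the threshold departs
from that of the $2$-clauses alone.

Rigorous work has mostly concerned substitutes for the backbone. Bollob\'as, Borgs, Chayes, Kim, and
Wilson~\cite{BBCKW} introduced a monotone variant, the \emph{spine}, and proved that its density is
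continuous for $k=2$. For $k\ge3$ the spine is discontinuous; see Istrate, Boettcher, and
Percus~\cite{IBP}, who also stress that spine and backbone can behave differently. That result rests
on the linear size of minimal unsatisfiable subformulas, so it gives no lower bound on the backbone
of the formula itself, before or after the threshold. Achlioptas and Ricci-Tersenghi~\cite{ART}
found, for $k\ge9$, variables that are frozen within individual clusters of solutions, which again
does not produce variables frozen in all solutions. We know of no earlier proof or disproof of the
prediction for any $k\ge3$.

The prediction has two natural readings, and we settle both. In the first, clauses are added one at
a time, and we watch the backbone until satisfiability is lost. Let $b_0$ be its size in the last
satisfiable formula, and let $b_j$ be its size $j$ clauses earlier. In
Section~\ref{sec:backbone} we prove, for every fixed $k\ge3$, that
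\[
        \Prob(b_0\le\delta n)\le C\delta^k\log(2/\delta),
        \qquad
        \E b_j\le C\left(ne^{-cj}+\frac1n\right).
\]
Thus the transition is of first order, and very abruptly so. With high probability the backbone is
empty until $O(\log n)$ clauses before the end. It acquires a positive density during a number of
final steps that is bounded in probability.

In the second reading, which is the literal one, we fix a density $\alpha_k+\eps$, let
$n\to\infty$, and then let $\eps\downarrow0$. In Section~\ref{sec:maxsat} we show that there is no
jump in this sense: the mean density of the backbone tends to zero. Averaged over densities in
$[\alpha_k,\alpha_k+\eps]$, it is $(\log(1/\eps))^{-1+o(1)}$, a decay slow enough to resemble a jump
in experiments. We also show that the expected minimum number of violated clauses at density
$\alpha_k+\eps$ lies between
\[
        \frac{c\,\eps n}{\log(1/\eps)}
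        \qquad\text{and}\qquad
        \frac{C\,\eps n\log\log(1/\eps)}{\log(1/\eps)}.
\]
So the critical exponent of random MAX-$k$-SAT is $1$ for every $k\ge3$. For $k=2$ it is $3$, by a
theorem of Coppersmith, Gamarnik, Hajiaghayi, and Sorkin~\cite{CGHS}.
Section~\ref{sec:mixed} treats $(2+p)$-SAT.

Our starting point is the replacement principle of~\cite{Carenini1}. There, fixing a few variables
leaves some shortened random clauses, called helpers. Whether a clause excludes a given set of
assignments depends only on the coordinates frozen in that set. Counting these coordinates shows
that a helper with an appreciable chance of success can be replaced by a block of ordinary random
clauses. The helpers are replaced one at a time, and those with a small chance of success are
discarded at an additive cost. That cost is too large for our purposes, since a small backbone is
exactly the case we must understand. We instead exchange such a helper for a unit clause of small
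weight, and remove the unit clause by fixing its variable. This creates new helpers, and for
$k\ge3$ the resulting cycle contracts. The elimination step is the one used in the analysis of
unit-clause algorithms~\cite{ChaoFranco,ChvatalReed}. Capped hitting times and deletion estimates
also appear in~\cite{OpenAI1,OpenAI2}.

Some limits of the results should be stated. The two bounds for MAX-$k$-SAT differ by a factor
$\log\log(1/\eps)$. The fixed-density results are stated for a Poisson number of clauses. For
$(2+p)$-SAT, continuity is obtained only on average over $p$, and we do not locate the value of $p$
at which the order changes.

\section{Preliminaries and overview of the main theorem}
\label{sec:prelim}

Fix $k\ge3$. Unless indicated otherwise, $c$ and $C$ are positive constants depending only on $k$,
and $n$ is sufficiently large. For $V\subseteq[n]$, a \emph{$j$-clause on $V$} is a disjunction of
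$j$ literals on distinct variables of $V$. A \emph{random} $j$-clause is a uniformly chosen one, and
a $1$-clause is identified with its literal. A formula is a finite list of clauses, repetitions
allowed, and $G+H$ denotes concatenation.

Let $\opt(G)$ be the least number of clauses of $G$ violated by an assignment. Let $\beta(G)$ be the
size of the backbone, that is, the number of variables having the same value in all optimal
assignments. We say that a clause $Q$ \emph{raises} $G$ if $\opt(G+Q)=\opt(G)+1$. This happens
exactly when every literal of $Q$ is false in every optimal assignment of $G$. Hence, if $G$ is a
formula on $V$ and $|V|=v$, a random $j$-clause on $V$ raises $G$ with probability
\begin{equation}
\label{eq:qj}
        q_j(G)=2^{-j}\binom{\beta(G)}j\Big/\binom vj
        \le\left(\frac{\beta(G)}{2v}\right)^j=q_1(G)^j.
\end{equation}

Let $Q_1,Q_2,\ldots$ be independent random $k$-clauses on $[n]$, and put $F_m=Q_1+\cdots+Q_m$. Let
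$t_1<t_2<\cdots$ be the points of an independent Poisson process of rate one, put $t_0=0$, and let
$F(t)=F_m$ for $t_m\le t<t_{m+1}$. Equivalently, the possible $k$-clauses arrive independently, each
at rate
\[
        \rho=2^{-k}\binom nk^{-1}.
\]
Write $F_V(t)$ for the list of clauses of $F(t)$ whose variables all lie in $V$. We use three
standard facts about Poisson processes; see~\cite{LastPenrose} for the last two.
\begin{itemize}
\item \emph{Compensation.} If $Z(t,Q)\ge0$ depends only on $Q$, $t$, and the arrivals before time
$t$, then the sum of $Z$ over all arrivals has mean $\E\int\rho\sum_QZ(t,Q)\,dt$.
\item \emph{Mecke's formula.} If $Z(t,Q)\ge0$ may depend on all the arrivals other than $(t,Q)$
itself, then the same identity holds, with $Z$ on the right evaluated on the whole process.
\item \emph{Poincar\'e's inequality.} A function of $F(t)$ that changes by at most one when a
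clause is added has variance at most $t$.
\end{itemize}

Let $T$ be the first time at which $F(t)$ is unsatisfiable, and put $t_*=2^{k+1}n$. A union bound
over assignments gives $\Prob(T>t)\le2^n\exp(-2^{-k}t)$, so
\begin{equation}
\label{eq:horizon}
        \Prob(T>t_*)+\E(T-t_*)^+\le Ce^{-n}.
\end{equation}
For an integer $s\ge0$ and a formula $H$ on $V$, define
\[
        \tau_s(V,H)=\min\bigl\{t_*,\ \inf\{t\ge0:\opt(F_V(t)+H)>s\}\bigr\}.
\]
The extra clauses $H$ are present from time zero, and $s$ is the number of violations allowed. We
abbreviate $\tau_s([n],\varnothing)$ to $\tau_s$. The following lemma connects these times with
backbones.

\begin{lem}[Delay formula]
\label{lem:delay}
Fix a formula $H$ on $V$, and write $G_t=F_V(t)+H$ and $\tau=\tau_s(V,H)$. Let $Q$ be an
independent random $j$-clause on $V$. For $0\le t<\tau$,
\[
        \Prob\bigl(\tau_s(V,H+Q)\le t\mid F_V\bigr)=q_j(G_t)\one\{\opt(G_t)=s\}.
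\]
Consequently,
\[
        \E\bigl[\tau-\tau_s(V,H+Q)\bigr]=\E\int_0^\tau q_j(G_t)\one\{\opt(G_t)=s\}\,dt.
\]
\end{lem}

\begin{proof}
For $t<\tau$ we have $\opt(G_t)\le s$. So $\opt(G_t+Q)>s$ if and only if $\opt(G_t)=s$ and $Q$
raises $G_t$. This gives the first identity, and integration over $t$ gives the second.
\end{proof}

Let $\ell$ be a random literal on $[n]$, independent of the process, and define its \emph{delay} by
\[
        \Delta_s=\tau_s-\tau_s([n],\ell).
\]
It measures how many ordinary clauses the unit clause $\ell$ is worth. Our main technical result is
the following.

\begin{thm}[Delay theorem]
\label{thm:delay}
For every $k\ge3$ there are $\lambda,C>0$ such that, for all sufficiently large $n$, all $s\ge0$,
and all $R\ge0$,
\[
        \Prob(\Delta_s\ge R)\le C\bigl(e^{-\lambda R}+n^{-2}\bigr).
\]
In particular, since $\Delta_s\le t_*$, the mean $\E\Delta_s$ is bounded uniformly in $n$ and $s$.
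\end{thm}

\subsection{Overview of the proof}

Satisfy the unit clause by fixing its variable. The clauses containing the opposite literal become
a Poisson number of random $(k-1)$-clauses, with bounded mean. As $k\ge3$, we may strengthen each of
them to a random $2$-clause. These are our helpers.

Consider one helper, with all the others held fixed. While the backbone has density at most
$2\eta$, the helper is at most $\eta$ times as likely to raise the formula as a unit clause is. Once
the density is larger, the arriving $k$-clauses raise the formula at a rate bounded below in terms
of $\eta$, so this stage is short. Roughly, then,
\[
        \text{cost of a helper}\ \le\ \eta\cdot(\text{cost of a unit clause})+O_\eta(1),
\]
while a unit clause costs no more than a bounded expected number of helpers. For small $\eta$ the
two inequalities force both costs to be bounded.

To obtain an exponential tail we run this argument on exponential moments. The difficulty is that
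the delays of different helpers are not independent. Lemma~\ref{lem:large} deals with this by a
monotonicity argument in forward time.

The applications then follow from Lemma~\ref{lem:delay}. Given the process, the probability that
$\Delta_0\ge R$ is half the density of the backbone at time $\tau_0-R$. For $s\ge1$, the time spent
with optimum $s$ is at most the delay of each of the $s$ violated clauses, and a long delay is too
rare to be shared by so many clauses.

\section{Exchanging helpers and unit clauses}
\label{sec:exchange}

Fix $s\ge0$, and write $\tau(V,H)$ for $\tau_s(V,H)$. Set
\[
        A=\exp(k2^k),\qquad
        \eta=\frac1{8A},\qquad
        \kappa=\left(\frac\eta4\right)^k,\qquad
        \lambda=\frac\kappa4,
\]
and let $\psi(x)=\min\{e^{\lambda x},n^2\}$. For $x,y\ge0$,
\begin{equation}
\label{eq:psi}
        \psi(x+y)\le e^{\lambda y}\psi(x),
        \qquad\text{and}\qquad
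        0\le\psi'\le\lambda\psi\ \text{ almost everywhere}.
\end{equation}
Throughout this section, $V\subseteq[n]$ has size $v\ge n/2$. Let $H_h$ be a list of $h$ random
$2$-clauses on $V$, and let $\ell$ be a random literal on $V$, all independent of each other and of
the process. Define
\[
\begin{aligned}
        P_v(h)&=\E\,\psi\bigl(\tau(V,\varnothing)-\tau(V,H_h)\bigr),\\
        U_v(h)&=\E\,\psi\bigl(\tau(V,\varnothing)-\tau(V,H_h+\ell)\bigr).
\end{aligned}
\]
By symmetry these depend on $V$ only through $v$. They lie in $[1,n^2]$ and are nondecreasing in
$h$, and $P_v(0)=1$.

For a formula $G$ on $V$, let $\K(G)$ be the set of $k$-clauses on $V$ that raise $G$.

\begin{lem}[Pointwise comparison]
\label{lem:pointwise}
Every formula $G$ on $V$ satisfies
\[
        q_2(G)\le\eta\,q_1(G)+\one\{q_1(G)>\eta\}.
\]
Moreover, if $q_1(G)>\eta$, then $\rho|\K(G)|\ge\kappa$.
\end{lem}

\begin{proof}
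The first claim follows from $q_2\le q_1^2\le1$. If $q_1(G)>\eta$, then
$\beta(G)>2\eta v\ge\eta n$. Since $|\K(G)|=\binom{\beta(G)}k$, for large $n$ we get
\[
        \rho|\K(G)|=2^{-k}\binom{\beta(G)}k\Big/\binom nk\ge2^{-k}(\eta/2)^k=\kappa.\qedhere
\]
\end{proof}

The time spent with a large backbone has mean at most $1/\kappa$. We need a version of this fact in
which time is weighted by the remaining life of the formula \emph{without} its extra clauses.

\begin{lem}[Large backbones are short-lived]
\label{lem:large}
Fix a formula $H$ on $V$, and put $G_t=F_V(t)+H$, $\tau=\tau(V,H)$, and
$\sigma=\tau(V,\varnothing)$. Let $\mathcal E_t$ be the event that $t<\tau$, $\opt(G_t)=s$, and
$q_1(G_t)>\eta$. Then
\[
        \E\int_0^{t_*}\psi(\sigma-t)\one_{\mathcal E_t}\,dt\le\frac2\kappa\,\E\,\psi(\sigma-\tau).
\]
\end{lem}

\begin{proof}
Let $F'_V$ be an independent copy of the process $F_V$. For a formula $G$ on $V$ and $t\le t_*$, put
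\[
        L(G)=\inf\{r\ge0:\opt(G+F'_V(r))>s\},
        \qquad
        W_t(G)=\E\,\psi\bigl(\min\{L(G),t_*-t\}\bigr).
\]
By the Markov property, on $\{t\le\sigma\}$ the conditional mean of $\psi(\sigma-t)$, given the
process up to time $t$, is $W_t(F_V(t))$. The same holds at the stopping time $\tau\le\sigma$.

Let $\K$ be any set of $k$-clauses on $V$ whose total rate $a=\rho|\K|$ is at least $\kappa$. Let
$\xi$ be the first time at which $F'_V$ receives a clause from $\K$, and call that clause $Q$. Then
$\xi$ is exponential with rate $a$, the clause $Q$ is uniform in $\K$, and $\xi$, $Q$, and the
process after $\xi$ are independent. Ignoring the arrivals before $\xi$ can only prolong the life of
$G$. Hence $L(G)\le\xi+L'$, where $L'$ is the life of $G+Q$ under the process after $\xi$. By
\eqref{eq:psi},
\begin{equation}
\label{eq:wait}
        W_t(G)\le\frac a{a-\lambda}\cdot\frac1{|\K|}\sum_{Q\in\K}W_t(G+Q)
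        \le\frac2\kappa\,\rho\sum_{Q\in\K}W_t(G+Q).
\end{equation}

On $\mathcal E_t$, Lemma~\ref{lem:pointwise} allows us to apply \eqref{eq:wait} with $G=F_V(t)$ and
$\K=\K(G_t)$. The left-hand side in the statement is therefore at most
\[
        \frac2\kappa\,\E\int_0^{\tau}\one\{\opt(G_t)=s\}\,
        \rho\sum_{Q\in\K(G_t)}W_t(F_V(t)+Q)\,dt.
\]
An arrival from $\K(G_t)$ while $\opt(G_t)=s$ is precisely an arrival that ends the interval
$[0,\tau)$. By compensation, the last expectation equals
$\E[W_\tau(F_V(\tau));\,0<\tau<t_*]$, and this is at most $\E\,\psi(\sigma-\tau)$.
\end{proof}

\begin{prop}[Replacing a helper]
\label{prop:replace}
For all $v\ge n/2$ and $h\ge0$,
\[
        P_v(h+1)\le\tfrac32P_v(h)+\eta\,U_v(h).
\]
\end{prop}

\begin{proof}
Condition on $H=H_h$, and use the notation of Lemma~\ref{lem:large}. For $j\in\{1,2\}$, let $Q$ be
an independent random $j$-clause on $V$. We have
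\[
        \psi\bigl(\sigma-\tau(V,H+Q)\bigr)-\psi(\sigma-\tau)
        =\int_0^\tau\psi'(\sigma-t)\one\{\tau(V,H+Q)\le t\}\,dt.
\]
By Lemma~\ref{lem:delay}, the mean of this quantity is
\[
        I_j=\E\int_0^\tau\psi'(\sigma-t)\,q_j(G_t)\one\{\opt(G_t)=s\}\,dt.
\]
Lemma~\ref{lem:pointwise}, \eqref{eq:psi}, and Lemma~\ref{lem:large} give
\[
        I_2\le\eta I_1+\lambda\,\E\int_0^{t_*}\psi(\sigma-t)\one_{\mathcal E_t}\,dt
        \le\eta I_1+\tfrac12\E\,\psi(\sigma-\tau).
\]
Averaging over $H$ yields
$P_v(h+1)-P_v(h)\le\eta\,(U_v(h)-P_v(h))+\frac12P_v(h)$.
\end{proof}

\begin{prop}[Eliminating a unit clause]
\label{prop:eliminate}
Let $v-1\ge n/2$ and $h\ge0$. There is a Poisson variable $D$ with $\E2^D\le A$ such that
\[
        U_v(h)\le\E P_{v-1}(h+D)+\frac hv\,\E U_{v-1}(h+D)+4h^2.
\]
\end{prop}

\begin{proof}
Condition on $\ell$, and let $V'$ be $V$ with the variable of $\ell$ removed. Build a formula $H'$
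on $V'$ from two groups of clauses.
\begin{enumerate}[label=(\alph*)]
\item From $H_h$, discard the clauses containing $\ell$, delete $\bar\ell$ from the clauses
containing it, and keep the rest.
\item From each clause of $F_V(t_*)$ containing $\bar\ell$, keep two of the other $k-1$ literals,
chosen uniformly at random.
\end{enumerate}
Take an assignment on $V'$ and extend it by making $\ell$ true. For every $t\le t_*$, it violates no
more clauses of $F_V(t)+H_h+\ell$ than of $F_{V'}(t)+H'$. Also $F_{V'}(t)$ is a sublist of $F_V(t)$.
Hence
\[
        \tau(V,\varnothing)-\tau(V,H_h+\ell)\le\tau(V',\varnothing)-\tau(V',H').
\]

The formula $H'$ is independent of $F_{V'}$. The number $N$ of clauses shortened in (a) is binomial
with parameters $h$ and $1/v$. The number $D$ of clauses in (b) is independent of $H_h$ and Poisson,
with mean
\[
        t_*\rho\,2^{k-1}\binom{v-1}{k-1}\le\frac{kt_*}{2n}=k2^k.
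\]
Thus $\E2^D\le A$. Given the number of clauses of each type, $H'$ consists of $N$ random literals
and at most $h+D$ random $2$-clauses on $V'$, all independent.

The cases $N=0$ and $N=1$ give the first two terms, since $\Prob(N=1)\le h/v$. The case $N\ge2$ has
probability at most $(h/v)^2\le4h^2/n^2$, and there we use $\psi\le n^2$.
\end{proof}

\begin{rem}
Step (b) is the only place where $k\ge3$ is needed. For $k=2$ the new helpers are themselves unit
clauses, and the factor $\eta$ is not available.
\end{rem}

\section{Proof of the delay theorem}
\label{sec:proof}

We now feed the two propositions into each other. The weight $2^{-h}$ absorbs the dependence on the
number of helpers.

\begin{proof}[Proof of Theorem~\ref{thm:delay}]
For $v\ge n/2$, put
\[
        X_v=\sup_{h\ge0}2^{-h}P_v(h),
        \qquad
        Y_v=\sup_{h\ge0}2^{-h}U_v(h).
\]
Both are at most $n^2$. Proposition~\ref{prop:replace} and $P_v(0)=1$ give
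$X_v\le\max\{1,\frac34X_v+\frac\eta2Y_v\}$, and hence
\begin{equation}
\label{eq:XY}
        X_v\le1+2\eta Y_v.
\end{equation}

Now let $v-1\ge n/2$. If $h\le\sqrt n$, then $h/v\le2/\sqrt n$. Since $4h^22^{-h}\le5$ for every
integer $h\ge0$, Proposition~\ref{prop:eliminate} gives
\[
        2^{-h}U_v(h)\le AX_{v-1}+\frac{2A}{\sqrt n}Y_{v-1}+5.
\]
If $h>\sqrt n$, the same inequality holds because its left-hand side is at most
$n^22^{-\sqrt n}\le1$. Using \eqref{eq:XY} and $2A\eta=1/4$, we obtain for large $n$
\[
        Y_v\le A+5+\left(2A\eta+\frac{2A}{\sqrt n}\right)Y_{v-1}\le A+5+\tfrac12Y_{v-1}.
\]
Iterate from $v=\lceil n/2\rceil$ up to $v=n$. This gives
\[
        \E\,\psi(\Delta_s)=U_n(0)\le Y_n\le2A+10+n^22^{-\lfloor n/2\rfloor}\le2A+11.
\]
None of the estimates depends on $s$. The theorem follows from Markov's inequality, since
$1/\psi(R)\le e^{-\lambda R}+n^{-2}$.
\end{proof}

\section{The backbone of random \texorpdfstring{$k$}{k}-SAT}
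\label{sec:backbone}

Let $M$ be the least $m$ for which $F_m$ is unsatisfiable, so that $T=t_M$. Put
\[
        b_j=\beta(F_{M-1-j})\quad(0\le j<M),
        \qquad
        b_j=0\quad(j\ge M).
\]
The backbone can only grow while the formula stays satisfiable, so $b_0\ge b_1\ge\cdots$. Write
$\theta(t)=\beta(F(t))/n$ for $t\ge0$, and $\theta(t)=0$ for $t<0$.

\begin{lem}[The backbone before the end]
\label{lem:before}
For every $R>0$,
\[
        \E\,\theta(\tau_0-R)\le C\bigl(e^{-\lambda R}+n^{-2}\bigr).
\]
\end{lem}

\begin{proof}
Lemma~\ref{lem:delay}, with $s=0$ and $j=1$, gives
$\Prob(\Delta_0\ge R\mid F)=\frac12\theta(\tau_0-R)$. Take expectations and apply
Theorem~\ref{thm:delay}.
\end{proof}

\begin{thm}[The backbone jumps]
\label{thm:jump}
For every fixed $k\ge3$ there are $c,C>0$ such that the following hold for all sufficiently large
$n$.
\begin{enumerate}[label=(\roman*)]
\item For every $0<\delta\le1$, $\ \Prob(b_0\le\delta n)\le C\delta^k\log(2/\delta)$.
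\item For every $j\ge0$, $\ \E b_j\le C(ne^{-cj}+1/n)$.
\end{enumerate}
In particular, with high probability $b_j=0$ for all $j\ge(2/c)\log n$.
\end{thm}

\begin{proof}
For (i), we may assume $\delta\ge1/n$, since the clause $Q_M$ raises $F_{M-1}$ and so $b_0\ge k$. By
compensation and \eqref{eq:qj},
\[
\begin{aligned}
        \Prob(b_0\le\delta n)
        &=\E\int_0^Tq_k(F(t))\one\{\theta(t)\le\delta\}\,dt\\
        &\le\E\int_0^T\min\{\delta^k,\delta^{k-1}\theta(t)\}\,dt\\
        &\le\delta^k\,\E(T-t_*)^+
          +\int_0^{t_*}\min\bigl\{\delta^k,\ \delta^{k-1}\E\,\theta(\tau_0-R)\bigr\}\,dR.
\end{aligned}
$$
\]
In the last integral, use the first term of the minimum for $R\le\lambda^{-1}\log(1/\delta)$, and
Lemma~\ref{lem:before} for larger $R$. Together with \eqref{eq:horizon}, this bounds the probability
by
\[
        \lambda^{-1}\delta^k\log(1/\delta)+C\delta^k+C\delta^{k-1}/n,
\]
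which proves (i).

For (ii), put $R=(j+1)/2$, and let $\mathcal A$ be the event that $j<M$ and
$t_M-t_{M-1-j}\ge R$. The arrival times are independent of the sequence of clauses. Given a sequence
with $j<M$, the difference $t_M-t_{M-1-j}$ is therefore a sum of $j+1$ independent standard
exponential variables. By the Paley--Zygmund inequality, $\mathcal A$ has conditional probability at
least $1/8$.

On $\mathcal A\cap\{T\le t_*\}$, the formula $F(\tau_0-R)$ is satisfiable and contains $F_{M-1-j}$,
so $b_j\le n\theta(\tau_0-R)$. Hence
\[
        \tfrac18\E b_j\le\E[b_j\one_{\mathcal A}]\le n\,\E\,\theta(\tau_0-R)+n\,\Prob(T>t_*).
\]
Lemma~\ref{lem:before} and \eqref{eq:horizon} give (ii). The last assertion follows from Markov's
inequality and the monotonicity of $b_j$.
\end{proof}

\section{Random MAX-\texorpdfstring{$k$}{k}-SAT}
\label{sec:maxsat}

We turn to the unsatisfiable side. In this section we use the existence of the
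threshold~\cite{Carenini2,OpenAI1}: for every $k\ge3$ there is $\alpha_k>0$ such that
$T/n\to\alpha_k$ in probability. The first-moment bound gives $\alpha_k\le2^k\log2$. Put
\[
        u(t)=\E\opt(F(t)).
\]
The limit of $u(\alpha n)/n$ exists for every $\alpha$~\cite{BGT}, although we do not need this. By
compensation,
\begin{equation}
\label{eq:derivative}
        u'(t)=\E q_k(F(t))=2^{-k}\,\E\,\theta(t)^k+O(1/n).
\end{equation}
In particular $u$ is $1$-Lipschitz. Since $u(\alpha n)=o(n)$ for every $\alpha<\alpha_k$, it follows
that
\begin{equation}
\label{eq:zero}
        u(\alpha_kn)=o(n).
\end{equation}

The first lemma bounds the time gained by allowing one more violation.

\begin{lem}[Duration of a level]
\label{lem:level}
For $1\le s\le n$, we have $\E[\tau_s-\tau_{s-1}]\le C\log(en/s)$.
\end{lem}

\begin{proof}
For an arrival $x=(t,Q)$ with $t\le t_*$, let $\sigma_x$ be the value of $\tau_{s-1}$ in the process
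with $x$ deleted. Let $\sigma'_x$ be its value in the process with $x$ moved to time zero. Then
$\sigma'_x\le\tau_{s-1}$.

Suppose that $\tau_s-\tau_{s-1}>R\ge0$. Just before time $\tau_s$ the optimum equals $s$. Choose an
optimal assignment at that moment. If $x$ is one of the $s$ arrivals that it violates, then deleting
$x$ keeps the optimum at most $s-1$ at all times before $\tau_s$. So $\sigma_x\ge\tau_s$, and
$\sigma_x-\sigma'_x>R$. By Mecke's formula,
\[
        s\,\Prob(\tau_s-\tau_{s-1}>R)
        \le\E\,\#\{x:\sigma_x-\sigma'_x>R\}
        =t_*\,\Prob\bigl(\tau_{s-1}-\tau_{s-1}([n],Q)>R\bigr),
\]
where $Q$ is an independent random $k$-clause. Strengthening $Q$ to a randomly chosen one of its
literals shows that the last probability is at most $\Prob(\Delta_{s-1}>R)$. Theorem~\ref{thm:delay}
now gives
\[
        \Prob(\tau_s-\tau_{s-1}>R)\le\min\left\{1,\ \frac{Cn}s\bigl(e^{-\lambda R}+n^{-2}\bigr)\right\}.
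\]
Integrate over $0\le R\le t_*$.
\end{proof}

The second lemma goes in the opposite direction. If a few random clauses tend to raise the optimum,
then a clause whose literals are all heavily opposed must be violated, and a random formula has
linearly many such clauses.

\begin{lem}[A large slope forces many violations]
\label{lem:slope}
There is $C_0=C_0(k)$ with the following property. For every integer $d\ge2$, all sufficiently
large $n$ in terms of $d$, and all $t\in[\alpha_kn,t_*]$,
\[
        u'(t)\ge\frac3d
        \quad\Longrightarrow\quad
        u(t)\ge d^{-C_0d}\,n.
\]
\end{lem}

\begin{proof}
Write $F=F(t)$. Let $H$ be an independent list of $d$ random $(k-1)$-clauses on $[n]$, and put
\[
        p(F)=\Prob\bigl(\opt(F+H)\ge\opt(F)+2\mid F\bigr).
\]
We first show that $\E p(F)\ge1/d$. Extending each clause of $H$ by a random literal on a further
variable weakens it to a random $k$-clause. For $j<d$, the law of $F$ with $j$ random $k$-clauses
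added is within $o(1)$ of the law of $F$ in total variation, because the number of clauses of $F$ is
Poisson with mean of order $n$. Adding the $d$ clauses one at a time and using
\eqref{eq:derivative}, we get
\[
        \E[\opt(F+H)-\opt(F)]\ge d\,u'(t)-o(1)\ge2.
\]
The increment is at most $d$, so its mean is at most $1+d\,\E p(F)$. Thus $\E p(F)\ge1/d$.

Introduce $k$ new variables $z_1,\ldots,z_k$, and let every $k$-clause involving a new variable also
arrive at rate $\rho$. Let $F^+$ be the resulting formula at time $t$. The expected number of
additional clauses is $O(1)$, so $\E\opt(F^+)\le u(t)+C$. The number of clauses of $F^+$ that are
violated by every optimal assignment is at most $\opt(F^+)$. Let $Q=z_1\vee\cdots\vee z_k$. Mecke's
formula and symmetry give
\begin{equation}
\label{eq:mecke}
        u(t)+C\ge t\,\Prob(\text{every optimal assignment of $F^++Q$ violates $Q$}).
\end{equation}

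Let $\mathcal B$ be the event that no clause of $F^+$ contains a positive new literal or two new
variables, and that each $\bar z_i$ occurs in exactly $d$ clauses. This event is independent of $F$.
Clauses with two new variables have expected number $O(1/n)$. Among the other clauses, the numbers
of occurrences of the $2k$ new literals are independent Poisson variables with a common mean
$\mu=kt/(2(n-k+1))$, which lies between two positive constants. Hence
\[
        \Prob(\mathcal B)\ge\tfrac12e^{-2k\mu}\left(\frac{\mu^d}{d!}\right)^k\ge d^{-Cd}.
\]
On $\mathcal B$, let $H_i$ consist of the $d$ clauses containing $\bar z_i$, with that literal
deleted. Given $\mathcal B$ and $F$, the lists $H_1,\ldots,H_k$ are independent copies of $H$.

Making all the new variables false shows that $\opt(F^++Q)\le\opt(F)+1$. An assignment with $z_i$
true violates at least $\opt(F+H_i)$ clauses. So the event in \eqref{eq:mecke} holds whenever
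$\mathcal B$ holds and $\opt(F+H_i)\ge\opt(F)+2$ for all $i$. By Jensen's inequality,
\[
        u(t)+C\ge t\,\Prob(\mathcal B)\,\E[p(F)^k]\ge\alpha_kn\,d^{-Cd}d^{-k}.
\]
The lemma follows for large $n$.
\end{proof}

\begin{thm}[Behaviour above the threshold]
\label{thm:above}
For every fixed $k\ge3$ there are $c,C,\eps_0>0$ such that the following hold for every fixed
$0<\eps<\eps_0$ and all sufficiently large $n$. Put $\Lambda=\log(1/\eps)$.
\begin{enumerate}[label=(\roman*)]
\item The expected minimum number of violated clauses satisfies
\[
        \frac{c\,\eps n}\Lambda\le u\bigl((\alpha_k+\eps)n\bigr)\le\frac{C\,\eps n\log\Lambda}\Lambda.
\]
\item For every $\alpha\in[\alpha_k,\alpha_k+\eps]$, we have
$\E\,\theta(\alpha n)^k\le C\log\Lambda/\Lambda$.
\item The average density of the backbone satisfies
\[
        \frac c\Lambda\le\frac1\eps\int_{\alpha_k}^{\alpha_k+\eps}\E\,\theta(\alpha n)\,d\alpha
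        \le\frac{C\log\Lambda}\Lambda.
\]
\end{enumerate}
In particular,
\[
        \lim_{\alpha\downarrow\alpha_k}\ \limsup_{n\to\infty}\ \E\,\theta(\alpha n)=0.
\]
\end{thm}

\begin{proof}
Write $t_-=\alpha_kn$ and $t_+=(\alpha_k+\eps)n$, so that $t_+<t_*$.

We begin with the lower bound in (i). Let $S=\lfloor c_1\eps n/\Lambda\rfloor$. By
Lemma~\ref{lem:level},
\[
        \E[\tau_S-\tau_0]\le C\sum_{s=1}^S\log\frac{en}s\le CS\log\frac{e^2n}S\le\frac{\eps n}4,
\]
provided that $c_1=c_1(k)$ is small enough. By Markov's inequality, $\tau_S-\tau_0\le\eps n/2$ with
probability at least $1/2$. Also $\tau_0\le(\alpha_k+\eps/2)n$ with high probability. Hence
$\tau_S\le t_+$, and so $\opt(F(t_+))>S$, with probability at least $1/3$. This gives
$u(t_+)\ge S/3$.

Next, \eqref{eq:zero} and the Lipschitz property give $u(t)\le2\eps n$ on $[t_-,t_+]$. Let $d$ be
the largest integer with $d^{-C_0d}>2\eps$. If $\eps_0$ is small, then $d\ge2$ and
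$d\ge c\Lambda/\log\Lambda$. Lemma~\ref{lem:slope} shows that $u'(t)<3/d$ throughout $[t_-,t_+]$. By
\eqref{eq:derivative}, this proves (ii). Integrating and using \eqref{eq:zero} proves the upper
bound in (i).

Since $q_k(F(t))\le\theta(t)$, we have $\int_{t_-}^{t_+}\E\,\theta(t)\,dt\ge u(t_+)-u(t_-)$. The
lower bound in (iii) now follows from (i) and \eqref{eq:zero}. For the upper bound, put
$S'=\lceil2u(t_+)\rceil$. By (i) and Poincar\'e's inequality, $\opt(F(t_+))\le S'$ with high
probability. Lemma~\ref{lem:delay} and Theorem~\ref{thm:delay} give, for each $s$,
\begin{equation}
\label{eq:perlevel}
        \E\int_0^{\tau_s}\theta(t)\one\{\opt(F(t))=s\}\,dt=2\,\E\Delta_s\le C.
\end{equation}
Summing over $s\le S'$, we obtain $\int_0^{t_+}\E\,\theta(t)\,dt\le C(S'+1)+o(n)$. The upper bound
in (i) completes the proof of (iii). The final assertion follows from (ii) and Jensen's inequality.
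\end{proof}

\begin{rem}
For $\alpha<\alpha_k$, Theorem~\ref{thm:jump} shows that the backbone of $F(\alpha n)$ is empty with
high probability. So the limiting mean density of the backbone is continuous at $\alpha_k$ from both
sides.
\end{rem}

\section{Random \texorpdfstring{$(2+p)$}{(2+p)}-SAT}
\label{sec:mixed}

In this section random $2$-clauses arrive at rate $1$, and random $3$-clauses arrive independently
at rate $r\ge0$. The proportion of $3$-clauses is thus $p=r/(1+r)$. We keep the notation $F(t)$,
$F_V(t)$, and $\theta(t)$ for this process. Let $T^{(r)}$ be the first time at which the formula is
unsatisfiable, and let $\theta^{(r)}$ be the density of the backbone just before that time.

The $2$-clauses alone satisfy $T^{(0)}/n\to1$ in probability~\cite{ChvatalReed,Goerdt}. Achlioptas,
Kirousis, Kranakis, and Krizanc~\cite{AKKK} proved that $T^{(r)}/n\to1$ still holds for $p\le2/5$.
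They also proved that, for $p>0.695$, there is $\eps>0$ such that $T^{(r)}<(1-\eps)n$ with high
probability. We show that this distinction governs the order of the transition.

The recursion is simpler here, because the process itself supplies $2$-clauses. However, fixing a
variable now creates unit clauses as well, and we need their mean number to be less than one.

\begin{prop}[Bounded delay before the $2$-clauses become critical]
\label{prop:mixed}
For fixed $r\ge0$ and $0<\eps<1$,
\[
        \E\int_0^{\min\{T^{(r)},(1-\eps)n\}}\theta(t)\,dt\le C_{r,\eps}.
\]
\end{prop}

\begin{proof}
Define $\tau(V,H)$ as in Section~\ref{sec:prelim}, with $s=0$ and with $(1-\eps)n$ in place of
$t_*$. Lemma~\ref{lem:delay} holds with the same proof. Let $|V|=v\ge n/2$.

Before time $\tau(V,H)$, the arriving $2$-clauses make $G_t=F_V(t)+H$ unsatisfiable at rate
$q_2(G_t)\binom v2/\binom n2\ge q_2(G_t)/5$, and this can happen only once. By compensation and
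Lemma~\ref{lem:delay}, adding a random $2$-clause to any fixed $H$ therefore decreases
$\E\,\tau(V,H)$ by at most $5$.

Let $y_v(h)$ be the maximum of $\E[\tau(V,H)-\tau(V,H+\ell)]$ over all lists $H$ of at most $h$ unit
clauses on $V$, where $\ell$ is a random literal on $V$. Suppose that $v-1\ge n/2$. The variable of
$\ell$ occurs in $H$ with probability at most $2h/n$, and this case contributes at most $2h$.

Otherwise, remove that variable to obtain $V'$. Let $H'$ consist of the clauses of
$F_V((1-\eps)n)$ that contain $\bar\ell$, with this literal deleted. As in
Proposition~\ref{prop:eliminate},
\[
        \tau(V,H)-\tau(V,H+\ell)\le\tau(V',H)-\tau(V',H+H').
\]
The formula $H'$ is independent of $F_{V'}$. It consists of $D_1$ random literals and $D_2$ random
$2$-clauses on $V'$, where $D_1$ and $D_2$ are Poisson with means at most $1-\eps$ and $3r/2$.
Adding these clauses one at a time, literals first, gives
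\[
        y_v(h)\le2h+8r+\E\sum_{i=0}^{D_1-1}y_{v-1}(h+i).
\]
Put $Z_v=\sup_hy_v(h)/(h+1/\eps)$, so that $Z_v\le n$. We have
\[
        \E\sum_{i=0}^{D_1-1}\left(h+i+\frac1\eps\right)
        \le(1-\eps)\left(h+\frac1\eps\right)+\frac12
        \le\left(1-\frac\eps2\right)\left(h+\frac1\eps\right).
\]
Hence $Z_v\le2+8r+(1-\eps/2)Z_{v-1}$. Iterating from $v=\lceil n/2\rceil$ gives
$Z_n\le C_{r,\eps}$. By Lemma~\ref{lem:delay}, the expectation in the statement equals $2y_n(0)$,
which is at most $2Z_n/\eps$.
\end{proof}

\begin{thm}[The order of the $(2+p)$-SAT transition]
\label{thm:mixed}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For fixed $r\ge0$ and $0<\eps<1$, all sufficiently large $n$, and every $\delta>0$,
\[
        \Prob\bigl(T^{(r)}<(1-\eps)n,\ \theta^{(r)}\le\delta\bigr)\le C_{r,\eps}\,\delta.
\]
\item If $r_0$ is fixed and $T^{(r_0)}/n\to1$ in probability, then
\[
        \int_0^{r_0}\E\,\theta^{(r)}\,dr\longrightarrow0.
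\]
\end{enumerate}
In particular, for $p>0.695$ the last satisfiable formula has a backbone of linear size in
probability.
\end{thm}

\begin{proof}
Write $q_j=q_j(F(t))$. A satisfiable formula becomes unsatisfiable at rate $q_2+rq_3$, and this is
at most $(1+r)\theta(t)^2$. By compensation, the probability in (i) is at most $(1+r)\delta$ times
the expectation in Proposition~\ref{prop:mixed}. This proves (i).

For (ii), let $\pi_r(t)=\Prob(T^{(r)}\le t)$. The number of $3$-clauses present at time $t$ is
Poisson with mean $rt$, so
\[
        \partial_r\pi_r(t)=t\,\E\bigl[q_3;\ T^{(r)}>t\bigr].
\]
From \eqref{eq:qj} we get $\theta(t)q_2\le2q_3+2q_2/n$. Compensation gives
$\E\int_0^{T^{(r)}}q_2\,dt\le1$, and also
\[
\begin{aligned}
        \E\,\theta^{(r)}
        &\le\Prob\bigl(T^{(r)}\notin[n/2,2n]\bigr)
          +\int_{n/2}^{2n}\E\bigl[\theta(t)(q_2+rq_3);\ T^{(r)}>t\bigr]\,dt\\
        &\le\Prob\bigl(T^{(r)}\notin[n/2,2n]\bigr)+\frac2n
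          +\frac{2(2+r)}n\int_{n/2}^{2n}\partial_r\pi_r(t)\,dt.
\end{aligned}
\]
Under the natural coupling, $T^{(r_0)}\le T^{(r)}\le T^{(0)}$ for $r\le r_0$. So the first term
tends to zero uniformly in $r$. Integrating over $r$ gives
\[
        \int_0^{r_0}\E\,\theta^{(r)}\,dr
        \le o(1)+\frac{2(2+r_0)}n\int_{n/2}^{2n}\bigl(\pi_{r_0}(t)-\pi_0(t)\bigr)\,dt.
\]
Both $T^{(r_0)}/n$ and $T^{(0)}/n$ tend to $1$ in probability, so the right-hand side tends to zero.
\end{proof}

\section{Concluding remarks}
\label{sec:concluding}

\subsection{Why the two readings disagree}

Theorems~\ref{thm:jump} and~\ref{thm:above} describe the same mechanism on two time scales. By
\eqref{eq:perlevel}, each value $s$ of the optimum contributes only a bounded amount, in
expectation, to the time integral of the backbone density. For $s=0$, Theorem~\ref{thm:jump} places
this contribution in the last few steps before the formula becomes unsatisfiable. Just above the
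threshold, Theorem~\ref{thm:above} shows that each value of the optimum persists for about
$(\log(1/\eps))^{1+o(1)}$ steps on average. An observer at a fixed density therefore rarely sees a
large backbone.

\subsection{What the method leaves open}

We expect the lower bounds in Theorem~\ref{thm:above} to be of the correct order. The factor
$\log\log(1/\eps)$ comes from the probability $d^{-\Theta(d)}$ of a variable of degree $d$ in
Lemma~\ref{lem:slope}. Removing it seems to require showing that different choices of violated
clauses lead to substantially different assignments.

Our results concern variables frozen in all optimal assignments. They do not show that individual
clusters of solutions are frozen at a fixed density below $\alpha_k$ when $k$ is small. It would
also be interesting to have an analogue of Theorem~\ref{thm:jump} for graph colouring. There, fixing
the colour of a vertex leaves unary constraints on its neighbours, so the inequality
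$q_2\le q_1^2$, which drives our recursion, has no immediate counterpart.

\end{document}
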